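\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{Conjecture}[theo]{Conjecture}
\newtheorem{Opro}[theo]{Open Problem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\delta}
\newcommand{\lb}{\lambda}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sE}{\mathsf E}
\newcommand{\sI}{\mathsf I}
\newcommand{\sT}{\mathsf T}
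\newcommand{\pp}{\mathsf p}
\newcommand{\vv}{\mathsf v}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Analytic Arnold diffusion]{Arnold diffusion in nearly integrable Hamiltonian systems for analytic perturbations and all small $\eps$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Arnold diffusion is generic in the real-analytic category, without assuming convexity, for the systems
$$H(x,y)=h(y)+\eps P(x,y),\qquad x\in\T^n,\quad n\ge3.$$
Let $\Sigma$ be a connected piece of a level set of $h$ that is isoenergetically nondegenerate and contains no segment of rational direction. For a residual set of $P$, any finitely many balls centered on $\Sigma$ are visited by one orbit, in any prescribed order, for \emph{every} sufficiently small $\eps>0$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

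This paper concerns the nearly integrable systems
\begin{equation}\label{EqHam}
H(x,y)=h(y)+\eps P(x,y),\qquad (x,y)\in\T^n\times\cB,\quad n\ge3,
\end{equation}
where $\cB\subset\R^n$ is a closed ball and $h\in C^\infty(\cB)$. For nondegenerate $h$, KAM theory keeps the action $y$ almost constant on most orbits. When $n\ge3$ the KAM tori do not separate an energy level, and Arnold \cite{A64} gave an example in which $y$ drifts by an amount independent of $\eps$. He expected this to be the rule.

\begin{Conjecture}[\cite{A66}]
In the general case, any two neighborhoods of tori $y=y'$ and $y=y''$ that lie in one component of a level set of $h$ are joined by an orbit of \eqref{EqHam} once $\eps$ is small enough.
\end{Conjecture}

We prove this for nondegenerate $h$ and generic analytic $P$. The hypotheses are as follows. A \emph{polynomial} is a trigonometric polynomial in $x$ whose coefficients are polynomials in $y$.

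\begin{defi}
A connected, relatively open subset $\Sigma$ of $h^{-1}(E)\cap\operatorname{int}\cB$ is \emph{admissible} if
\begin{enumerate}
\item $\partial h\neq0$ on $\Sigma$, and $\partial^2h$ is nondegenerate on each tangent space of $\Sigma$;
\item $\Sigma$ contains no segment parallel to an integer vector.
\end{enumerate}
A \emph{space of perturbations} is a Fr\'echet space $\cX$, continuously included in $C^{20}(\T^n\times\cB)$, that contains the polynomials as a dense subspace.
\end{defi}

Condition (1) is isoenergetic nondegeneracy, with any signature. If $h$ has positive definite Hessian and $E>\min h$, then the whole level $h^{-1}(E)\subset\operatorname{int}\cB$ is admissible. For $\cX$ one may take the real functions that are continuous on $\{|\operatorname{Im}x|\le\sigma,\ \operatorname{dist}(y,\cB)\le\sigma\}$ and holomorphic inside, with the supremum norm and any fixed $\sigma>0$. One may also take the entire functions, or $C^r$ with $20\le r\le\infty$.

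\begin{theo}\label{ThmMain}
Let $n\ge3$, let $\Sigma\subset h^{-1}(E)$ be admissible and let $\cX$ be a space of perturbations. There is a residual set $\mathfrak R\subset\cX$ with the following property. Given $P\in\mathfrak R$ and open sets $U_1,\dots,U_M\subset\R^n$ that meet $\Sigma$, there is $\eps_0>0$ such that for every $\eps\in(0,\eps_0)$ the system \eqref{EqHam} has orbits in $H^{-1}(E)$ whose action visits the sets $U_i$ in any prescribed finite order.
\end{theo}

For \emph{a priori} stable systems such as \eqref{EqHam}, the earlier theorems of this kind assume that $h$ is convex and work in the smooth category. After Mather's announcement \cite{M04}, three degrees of freedom were treated by Cheng \cite{C17,C19}, by Kaloshin and Zhang \cite{KZ}, and by Gidea and Marco \cite{GM}. In any dimension, Bernard, Kaloshin and Zhang \cite{BKZ} obtained drift over a distance depending on $P$. The closest result is that of Cheng and Xue \cite{CX}, who connect arbitrary balls for every $n\ge3$ and a cusp-residual set of $C^r$ perturbations. In that notion of genericity $\eps$ ranges over a residual subset of an interval. Theorem \ref{ThmMain} goes further in three ways: it holds in the analytic category, it does not need convexity, and no value of $\eps$ is excluded.

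Analytic genericity was known when hyperbolicity is present before the perturbation. Gelfreich and Turaev \cite{GT} proved it for \emph{a priori} chaotic systems, and \cite{CL,DZ} treat \emph{a priori} unstable ones. Delshams and Zhang \cite{DZ} record the analytic \emph{a priori} stable case as open. Fayad, Paradela, Saprykina and Seara \cite{FPSS} recently constructed special analytic perturbations of integrable systems with drifting orbits, for a sequence of parameter values.

The proof has three ingredients.
\begin{enumerate}
\item \emph{The obstructions have codimension at least two} (Appendix \ref{AppGen}). Hence a generic ray $\{\eps P\}$ misses them. Cheng and Yan \cite{CY} introduced a dimension count for barrier functions, with perturbations that leave the invariant curves fixed. Analytic perturbations move the curves. As in \cite{GT}, we compare the curves of two different systems. The new point is to compare them only along one orbit, which starts at the minimum of the difference of their primitives. There the estimate is Lipschitz, so it survives approximation by polynomials in the manner of \cite{BT}.
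\item \emph{Transverse splitting is not needed} (Appendix \ref{AppOrbit}). Following \cite{Mo,GT,GLS}, we use recurrence and Birkhoff's theorem to reduce diffusion to the crossing of one invariant curve. A degree argument for a splitting potential, in the sense of \cite{El}, then replaces both Mather theory and lower bounds on the splitting.
\item \emph{The resonant dynamics is prescribed} (Sections \ref{SPath}--\ref{SProof}). We add a small, carefully chosen polynomial to an arbitrary one. The resulting chain of cylinders persists on an open set of $P$, uniformly as $\eps\to0$. The scaled normal forms are of the type used in \cite{BKZ,CX}. Strong resonances are crossed with a separatrix map (cf.\ \cite{Tr}) and an analogue of the ladder of \cite{CX}.
\end{enumerate}

Theorem \ref{ThmMain} does not contain all of \cite{CX}, which also covers $7\le r<20$, finitely smooth $h$, and perturbations independent of $y$. It gives no diffusion time. It also falls short of the conjecture for those components of $h^{-1}(E)$ on which the curvature vanishes somewhere, because our cylinders lose their twist at such points.

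\begin{Opro}
Show that for generic $P$ and all small $\eps$ some orbits cross the hypersurface where $\partial^2h$ degenerates on the tangent spaces of $h^{-1}(E)$.
\end{Opro}

The paper has the following plan.
\begin{enumerate}
\item Section \ref{SMain} reduces Theorem \ref{ThmMain} to three statements about transition chains.
\item Section \ref{SPath} constructs the frequency path and the normal forms.
\item Sections \ref{SEdge} and \ref{SVertex} treat the segments and the vertices of the path.
\item Section \ref{SProof} assembles the chain.
\end{enumerate}
The three appendices deal with invariant manifolds, connecting orbits and genericity.

\section{Proof of the main theorem}\label{SMain}

\subsection{Conventions and notations}
Put $m=n-2$, $\omega=\partial h$ and $\sA=\partial^2h$. The $C^{20}$ norm is $\|\cdot\|$. We write $a\asymp b$ if $a/b$ lies between positive constants, and $X_\tau^t$ for the Hamiltonian flow of a function $\tau$. Transversality is understood inside the energy level. An \emph{invariant graph} of an annulus map is an invariant Lipschitz graph over the angle.

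\subsection{The abstract framework}
Let $\Phi$ be the first return map of the flow on $H^{-1}(E)$ to a local section with coordinates $(\theta,\sI,\zeta)\in\T\times\R\times\R^{2m}$. Let $N$ be a compact, invariant, normally hyperbolic symplectic annulus for $\Phi$. We assume that $N$ is a graph over a region of the $(\theta,\sI)$-cylinder that contains $\{|\sI|\le4\}$ and is bounded by two invariant graphs. Write $F=\Phi|_N$, let $\cN$ be the union of the orbits through $N$, and let $W^u(z)$, $W^s(z)$ be the strong fibers of $z\in N$.

\begin{defi}\label{DefBlock}
The annulus $N$ is a \emph{block} if the following hold.
\begin{enumerate}
\item[(B1)] $F$ is a twist map, and $\sI$ oscillates by less than $1$ on each invariant graph.
\item[(B2)] For $z\in N\cap\{|\sI|\le3\}$ and $|t|\le1$ we are given $\mathsf x(z,t)\in W^u(z)\setminus N$, $D(z,t)\in\R$ and $\psi_t(z)\in N\cap\{|\sI|<4\}$, of one of two types.
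\begin{enumerate}
\item[(H1)] They do not depend on $t$, $D=0$, and $W^u(z)$ meets $W^s(N)$ transversally at $\mathsf x\in W^s(\psi_t(z))$.
\item[(H2)] There are $\nu\ge1$ and a function $\tau$ on an open part of the section, with $\tau\circ\Phi^\nu=\tau+1$, such that $(\mathsf x,D)$ is a nondegenerate solution of
\begin{equation}\label{EqLoop}
\mathsf x\in W^u(z),\qquad\tau(\mathsf x)=t,\qquad X_\tau^D(\mathsf x)\in W^s(N).
\end{equation}
The last point lies in $W^s(\psi_t(z))$. Moreover $\mathsf x(F^\nu z,t+1)=\Phi^\nu\mathsf x(z,t)$ and $D(F^\nu z,t+1)=D(z,t)$.
\end{enumerate}
\item[(B3)] On each invariant graph in $\{|\sI|\le3\}$, the angle of $\psi_t$ is an orientation preserving bi-Lipschitz homeomorphism of $\T$, uniformly in $t$.
\item[(B4)] All this persists for $H$ in an open subset of $C^{20}$. Over $\{|\sI|\le4\}$, the annulus, its fibers and the objects in (B2) are $C^8$ jointly in their variables and in the parameters of a family $H+\sum\lb_i\phi_i$. The bounds depend only on the number and the norms of the $\phi_i$.
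\end{enumerate}
The \emph{core} is $N\cap\{|\sI|<1\}$. A \emph{core torus} is a minimal invariant $2$-torus in $\cN$ that contains an essential simple closed curve of the core.
\end{defi}

In type (H2), the zeros of $D$ are homoclinic orbits. They are not assumed to be transverse.

\begin{defi}
A \emph{transition chain} is a cyclic sequence of blocks in which each block $N$ is linked to the next one $N'$ in one of two ways.
\begin{enumerate}
\item[(L1)] They have a common core torus, near which $\cN=\cN'$.
\item[(L2)] For $z$ on a closed curve in a core torus of $N$, the fiber $W^u(z)$ meets $W^s(N')$ transversally at a point of a fiber $W^s(z')$, and $z'$ describes an essential simple closed curve in the core of $N'$.
\end{enumerate}
We require the links to persist under small perturbations of $H$.
\end{defi}

We next define the barrier function of a block. Integrating $y\,dx$ along the verticals of $N$ gives a function $\varrho$ with $y\,dx|_N=I\,d\theta+d\varrho$, and $(\theta,I)$ are symplectic coordinates on $N$. Join $z=(\theta,I)$ to $\psi_t(z)=(\Theta,J)$ by a path that follows the unstable fiber, then the orbit of $X_\tau$, then the stable fiber. Lift $\Theta$ to $\R$ along this path, and let $S(z,t)$ be the integral of $y\,dx$ over it minus the increment of $\varrho$. For any family of paths $\gamma$,
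\begin{equation}\label{EqStokes}
\dt\int_\gamma y\,dx=\big[y\,dx(\dt\gamma)\big]+\int dy\wedge dx\,(\dt\gamma,\dot\gamma).
\end{equation}
The fibers are symplectically orthogonal to $W^{u}(N)$ and $W^s(N)$ respectively \cite{DLS}. Hence
\begin{equation}\label{EqdS}
dS=J\,d\Theta-I\,d\theta+D\,dt.
\end{equation}
If the twist is negative in $(\theta,I)$, we reverse the signs of $y\,dx$, $I$, $S$ and $D$.

Let $\Gamma=\{I=u'(\theta)\}$ be an invariant graph in $\{|\sI|<3\}$. Evaluating at $z=(\theta,u'(\theta))$, put
\begin{equation}\label{EqBarrier}
B(\theta,t)=u(\theta)+S(z,t)-u(\Theta),\qquad j(\theta,t)=J-u'(\Theta).
\end{equation}
These are functions on $\T\times[-1,1]$, and $dB=j\,d\Theta+D\,dt$. The sign of $j$ tells on which side of $\Gamma$ the point $\psi_t(z)$ lies.

\begin{defi}
A block is \emph{obstructed} if one of the following occurs in $\{|\sI|<3\}$.
\begin{enumerate}
\item[(O1)] Some invariant graph has rational rotation number.
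\item[(O2)] The type is (H2), and $D(z,\cdot)$ vanishes on an interval for some nonperiodic $z$.
\item[(O3)] Some invariant graph with irrational rotation number has an open arc $\cI$, meeting its minimal set, such that for each $\theta\in\cI$ there is $t$ with $D=0$ and $B(\theta,t)=\min B$.
\end{enumerate}
\end{defi}

\begin{theo}[Appendix \ref{AppOrbit}]\label{ThmOrbit}
Suppose that $H$ has a transition chain with no obstructed block. Then any finite sequence of open sets, each containing a core torus, is visited in that order by an orbit.
\end{theo}

\begin{theo}[Appendix \ref{AppGen}]\label{ThmGen}
Let a block persist on an open set $\mathfrak H\subset C^{20}$. The set of $P\in\cX$ such that, for some $\eps>0$, the Hamiltonian $h+\eps P$ lies in $\mathfrak H$ and its block is obstructed, is meagre.
\end{theo}

\subsection{Existence of the transition chain}

\begin{theo}[Section \ref{SProof}]\label{ThmChain}
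Let $U_1,\dots,U_M$ be open sets that meet $\Sigma$. For a dense set of $P_*\in\cX$ there are a neighborhood $\mathfrak V$ of $P_*$ and $\eps_0>0$ such that, for all $P\in\mathfrak V$ and $0<\eps<\eps_0$, the Hamiltonian $h+\eps P$ has a transition chain with a core torus in each $\T^n\times U_i$.
\end{theo}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Fix the $U_i$. The space $\cX$ is separable, so countably many of the open sets $\mathfrak V$ have dense union. Each $\mathfrak V\times(0,\eps_0)$ is covered by countably many open sets on each of which one chain persists. Apply Theorem \ref{ThmGen} to all the blocks of these chains, and remove the resulting meagre sets from the union of the $\mathfrak V$. What remains is residual. By Theorem \ref{ThmOrbit}, its elements have the required orbits for every $\eps<\eps_0$. Finally, intersect over all finite families $(U_i)$ taken from a countable base.
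\end{proof}

\section{The frequency path and the KAM normal form}\label{SPath}

\subsection{The choice of the frequency path}
Fix a polynomial $P_0$. Its \emph{walls} are the sets $\{y\in\Sigma:k\cdot\omega(y)=0\}$, where $k$ runs over the primitive vectors parallel to its nonzero Fourier modes.

By nondegeneracy, $y\mapsto\omega/|\omega|$ is a local diffeomorphism on $\Sigma$. A \emph{segment} is a lift of a short great circle arc. We use polygons made of segments, at whose vertices $\omega$ is parallel to an integer vector. For $y\in\Sigma$ put $K_y(Y)=\frac12\la\sA(y)Y,Y\ra$ on $T_y\Sigma=\omega(y)^\perp$.

At a vertex $v$, the form $K_v$ is a kinetic energy on the $(m+1)$-torus $\T_v=\T^n/\R\omega(v)$. Along a segment $\Omega$, the frequency stays in a rational plane $\Pi$, and the restriction $K_{\Omega,y}$ of $K_y$ to $\Pi^\perp$ is a kinetic energy on the $m$-torus $\T_\Omega=\T^n/\Pi$. The line $T_y\Omega$ is the $K_y$-orthogonal complement of $\Pi^\perp$. We call $\Omega$ \emph{non-null} if $K_y\ne0$ on this line for all $y\in\Omega$. In that case $K_{\Omega,y}$ is nondegenerate.

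Let $\Omega_+$ arrive at $v$ and $\Omega_-$ leave it, and let $Y_\pm$ be their tangents pointing away from $v$. Their \emph{directions} $g_\pm=\sA Y_\pm$ modulo $\omega(v)$ are rational directions of $\T_v$, defined up to positive factors. If $v$ lies on the wall of $k$ and $a=\la\sA k,k\ra\neq0$, we complete $q_0=k\cdot x$ to real linear coordinates $(q_0,q)\in\R\times\R^m$ on the cover of $\T_v$ such that
$$K_v=\tfrac a2p_0^2+\tfrac12\la\sB p,p\ra .$$

\begin{lem}\label{LmPath}
There is a closed embedded polygon in $\Sigma$ that meets every $U_i$, with non-null segments and with independent directions $g_\pm$ at each vertex. It meets the walls only at vertices, one wall at a time. At such a vertex $a\ne0$, and
\begin{equation}\label{EqDirections}
g_\pm=(\pm1,s_\pm),\qquad|\la\sB^{-1}s,s\ra|>1/|a|\quad\text{for all }s\in[s_-,s_+].
\end{equation}
\end{lem}

\begin{proof}
Walls are hypersurfaces, and two of them meet in codimension two. Points with rational frequency direction are dense in $\Sigma$ and in each wall. The tangent space to the wall of $k$ is $\{Y\in T\Sigma:\la\sA k,Y\ra=0\}$. If $a$ vanished on an open piece of this wall, the constant field $k$ would be tangent to that piece, and $\Sigma$ would contain a straight segment parallel to $k$.

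So there is an embedded closed curve through the $U_i$ that crosses the walls transversally, one at a time, at points where $a\ne0$. Near each crossing, deform it into two short segments with directions $(\pm1,s)$, where $|\la\sB^{-1}s,s\ra|$ is large. Approximate the rest by a polygon with very short sides. The null directions form a proper quadric, so a nearly null side can be replaced by two non-null sides of a thin triangle. Finally, move the vertices to rational points in general position, keeping on each wall those that lie on it.
\end{proof}

Vertices on a wall are called \emph{strong}, and the others \emph{weak}. At a weak vertex, the average of $P_0(\cdot,v)$ along $\omega(v)$ is constant. At a strong vertex it is a function $V(q_0)$. We may assume that $aV$ has a unique maximum, which is nondegenerate. Indeed, it suffices to add to $aV$ a small positive multiple of $\cos2\pi(q_0-q_0^*)$, where $q_0^*$ is a maximum point. Lagrange interpolation in $y$ does this at all strong vertices at once, and it creates no new wall.

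\subsection{The normal forms}
For a segment $\Omega$, choose integer coordinates $x=(q,\theta,\vartheta)\in\T^m\times\T\times\T$ in which $\omega=(0,\omega_\theta,\omega_\vartheta)$ on $\Omega$, with $\omega_\vartheta>0$.

\begin{lem}\label{LmNFEdge}
Let $P_1$ be smooth, and let $\mu Z_y(q)$ be the average of $P_1(\cdot,y)$ over $\Pi$. Suppose that the other modes $k$ of $P_1(\cdot,y)$, $y\in\Omega$, lie in a finite set and satisfy $|k\cdot\omega(y)|\ge c\operatorname{dist}(y,\partial\Omega)$. Let $\|P-P_1\|\le\eta\mu$, and let $y^*\in\Omega$ be at distance at least $R\sqrt\eps$ from $\partial\Omega$, where $R\ge1$. Then, for $y-y^*=O(\sqrt{\mu\eps})$, the flow on $H^{-1}(E)$ is equivalent to that of a time-periodic Hamiltonian
\begin{equation}\label{EqNFEdge}
\mathrm{const}\cdot\sI+K_{y^*}(p,\sI)+Z_{y^*}(q)+\mathcal R,\qquad|\mathcal R|_{C^7}\le C\eta+C_\mu(R^{-1}+\sqrt\eps).
\end{equation}
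The period is $O(\sqrt\eps)$, the norm involves only $(q,\theta,p,\sI)$, and $C$ does not depend on $\mu$ or $P_1$.
\end{lem}

\begin{proof}
Solve $\omega(y^*)\cdot d\chi=P_1(\cdot,y^*)-\mu Z_{y^*}$. All derivatives of $\chi(x)$ are $O(1/(R\sqrt\eps))$. In the variables $y=y^*+\sqrt{\mu\eps}\,Y-\eps\,d\chi(x)$,
$$\frac{H-E}{\mu\eps}=\frac{\omega(y^*)\cdot Y}{\sqrt{\mu\eps}}+\tfrac12\la\sA Y,Y\ra+Z_{y^*}(q)+\mathcal R,$$
with $\mathcal R$ as stated. Solve the equation $H=E$ for the last component of $Y=(p,\sI,Y_\vartheta)$, and take $\sqrt{\mu\eps}\,\vartheta/\omega_\vartheta$ as time.
\end{proof}

\begin{lem}\label{LmNFVertex}
Let $v$ be a vertex and let $G=K_v+[P]_v$ on $T^*\T_v$, where $[P]_v$ is the average of $P(\cdot,v)$ along $\omega(v)$. For $y-v=O(\sqrt\eps)$ there are smooth rescaled symplectic coordinates in which
$$(H-E)/\eps=\sI+G+O(\sqrt\eps)\quad\text{in }C^7\text{ on bounded sets}.$$
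The angle $\theta$ conjugate to $\sI$ has period $l\asymp\sqrt\eps$. The estimate is uniform for bounded $\|P\|$.
\end{lem}

\begin{proof}
Take integer coordinates with $\omega(v)=(0,\dots,0,\omega_n)$ and put $y=v+\sqrt\eps\,Y$. Then $(H-E)/\eps$ equals $\eps^{-1/2}\omega_nY_n+\frac12\la\sA Y,Y\ra+P(x,v)+O(\sqrt\eps)$ in $C^{19}$. One step of averaging in $x_n$ loses one derivative and multiplies the part depending on $x_n$ by $O(\sqrt\eps)$. After eight steps this part is $O(\eps^4)$ in $C^{11}$. For each $\eps$ the generating Hamiltonians may be replaced by close smooth approximations. Now put $\theta=\sqrt\eps\,x_n/\omega_n$ and $\sI=\omega_nY_n/\sqrt\eps$. Seven derivatives in $\theta$ cost a factor $\eps^{-7/2}$.
\end{proof}

\section{Dynamics along the frequency segments}\label{SEdge}

\subsection{Models}
\begin{defi}
Let $f$ be a symplectic map of an open subset of $\R^{2m}$ with a hyperbolic fixed point $o$. A \emph{loop} of $f$ consists of an integer $\nu\ge1$, a function $\tau$ with $\tau\circ f^\nu=\tau+1$, and a curve $(\mathsf x(t),D(t))$, $|t|\le1$, of nondegenerate solutions of
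$$\mathsf x\in W^u(o),\qquad\tau(\mathsf x)=t,\qquad X_\tau^D(\mathsf x)\in W^s(o),$$
such that $\mathsf x(t+1)=f^\nu\mathsf x(t)$ and $D(t+1)=D(t)$.
\end{defi}

For example, suppose that an autonomous Hamiltonian has a hyperbolic equilibrium with a homoclinic orbit that is transverse in its energy level. Then its time-one map has a loop with $D=0$. Indeed, if $\tau$ is the flow time from a transversal, then $X_\tau$ is transverse to the energy level.

\begin{defi}
A \emph{model} is a smooth symplectic return map
$$\Phi_0(\theta,\sI,\zeta)=(\theta+\varpi(\sI,\zeta),\,\sI,\,f_\sI(\zeta))$$
of a system that is invariant under translation of $\theta$, with the following properties. The map $f_\sI$ has a hyperbolic fixed point $o(\sI)$. The derivative of $\varpi(\sI,o(\sI))$ is nonzero. Either $o(0)$ has a transverse homoclinic orbit, or $f_0$ has a loop.
\end{defi}

\begin{pro}[Appendix \ref{AppNHIM}]\label{PropBlock}
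Let $\Phi_0$ be a model and let $\eta_1>0$ be small. Let $\Phi$ be a return map of $H\in C^{20}$, with $\theta\in\R/l\Z$ and $0<l\le1$. Suppose that $\Phi$ is sufficiently $C^6$-close to $\Phi_0$ followed by a rotation of $\theta$. In the transverse case suppose the same for the transition map along the homoclinic orbit. Then $\Phi$ has a block in the coordinates $(\theta/l,\sI/\eta_1,\zeta)$. Moreover:
\begin{enumerate}
\item the core tori become dense as the distance to $\Phi_0$ tends to zero;
\item there is an \emph{isolating neighborhood} of $\{\zeta=o(\sI),\ |\sI|\le2\eta_1\}$, independent of $\Phi$, such that every orbit that stays in it lies in $N$.
\end{enumerate}
The required closeness is uniform in $l$, in the rotation, and over compact families of models.
\end{pro}

This also produces links of type (L1). Suppose that the part of $\cN$ between two nearby core tori lies in the isolating neighborhood of a second block, over its core. Then this part is contained in $\cN'$, and its interior is open there. Any core torus between the two links the blocks, provided it is essential in $\cN'$.

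\subsection{The potential along a segment}
\begin{defi}
A \emph{well} for $K_{\Omega,y}$ is a function $L=\sum_{j=1}^m\sigma_j\ell_j(\xi_j)$ on an embedded cube $\{|\xi|_\infty\le\Xi\}\subset\T_\Omega$, $\Xi\ge4$. Here $\xi$ are affine coordinates in which $K_{\Omega,y}=\frac c2\sum\sigma_jp_j^2$, with $c>0$ and $\sigma_j=\pm1$, and
$$\ell_1(\xi)=\tfrac12\xi^2\pm\tfrac13\xi^3,\qquad\ell_j(\xi)=\tfrac12\xi^2\quad(j\ge2).$$
\end{defi}

The cube can be made as small as we like by increasing $c$. Whatever the signs, $K_{\Omega,y}-L$ is a product of saddles. The first factor has a homoclinic orbit in $|\xi_1|\le3/2$, and this orbit is transverse in the energy level of the product.

\begin{lem}\label{LmInterp}
Given wells at the two ends of a non-null segment $\Omega$, there is a smooth family of potentials $Z^0_y$ on $\T_\Omega$ with the following properties. Near each end, $Z^0_y=-L$ on the cube of the well. The Hamiltonian $K_{\Omega,y}+Z^0_y$ has a hyperbolic equilibrium that depends smoothly on $y\in\Omega$, and for each $y$ this equilibrium has a transverse homoclinic orbit.
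\end{lem}

\begin{proof}
The last property is open, so $Z^0_y$ may be kept constant near the ends. Starting from either well, subtract $\beta\xi_j^4$ from every $\ell_j$, with $\beta$ growing from $0$ to $1$. Then let the cubic coefficient go to zero. The first factor has a homoclinic orbit throughout. The resulting potentials are invariant under reflections of the coordinates. Up to reflections and reordering, the frames that diagonalize a form of given signature are connected. So the two potentials can be joined by moving the center and the frame along $\Omega$, shrinking the cube on the way.
\end{proof}

\begin{pro}\label{PropEdge}
There is $\eta>0$, depending only on $\Omega$ and $Z^0$, with the following property. In Lemma \ref{LmNFEdge}, suppose that $Z_y$ is $\eta$-close in $C^7$ to $Z_y^0$ plus a constant, on a fixed neighborhood of the equilibrium and of the homoclinic orbit. If $R$ is large and $\eps$ is small, then each $y^*$ gives a block. Blocks whose base points differ by a small multiple of $\sqrt{\mu\eps}$ are linked by \textup{(L1)}.
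\end{pro}

\begin{proof}
The time-one maps of $K_y(p,\sI)+Z_y^0(q)$, $y\in\Omega$, form a compact family of models. Their twist is nonzero because $\Omega$ is non-null. In a rotating frame the first term of \eqref{EqNFEdge} disappears and the norm of $\mathcal R$ is unchanged. So the iterate $\Phi^\nu$ of the period map whose total time is closest to $1$ is $C^6$-close to a rotated model. Apply Proposition \ref{PropBlock} to $\Phi^\nu$, for every initial time.

By the isolating property, the flow carries the resulting annuli to one another. An invariant graph of a twist map is determined by its rotation number when that number is irrational, so $\Phi$ preserves the boundary curves and the KAM curves. The annuli are $C^1$-close to that of the model. On them the restricted vector field therefore has bounded derivative, with $\partial\dot\theta/\partial\sI$ bounded away from zero. As the period is short, $\Phi|_N$ is itself a twist map.

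Finally, the coordinates at two nearby base points differ by a translation along the model annulus, up to an error $O_\mu(R^{-1}+\sqrt\eps)$. This gives the links.
\end{proof}

\section{Dynamics around complete resonances}\label{SVertex}

Fix a vertex $v$. We shall choose wells $L_\pm$ for the segments $\Omega_\pm$ at $v$, and then a potential on $\T_v$ that leads from one to the other.

\begin{defi}\label{DefPassage}
A mechanical Hamiltonian $G$ on $T^*\T_v$ has an \emph{$\eta$-passage} if it has three families $\gamma_+,\gamma_0,\gamma_-$ of hyperbolic periodic orbits, parametrized by the energy $\sE$, with the following properties. The families $\gamma_\pm$ are defined on closed half-lines with endpoints $\sE_\pm$, and $\gamma_0$ on an interval containing both endpoints.
\begin{enumerate}
\item The periods have nonzero derivative in $\sE$. Each orbit has a transverse homoclinic orbit, or its return map has a loop.
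\item There are transverse heteroclinic orbits from $\gamma_+(\sE_+)$ to $\gamma_0(\sE_+)$ and from $\gamma_0(\sE_-)$ to $\gamma_-(\sE_-)$.
\item The class of $\gamma_\pm$ is a positive multiple of $g_\pm$. For large $|\sE|$, its projection to $\T_{\Omega_\pm}$ is within $\eta$ of the center of $L_\pm$.
\end{enumerate}
A trigonometric polynomial $W$ on $\T_v$ is \emph{$\eta$-adapted} if its average along $g_\pm$ is $\eta$-close in $C^7$ to $-L_\pm$ plus a constant on $\{|\xi|_\infty\le2\}$.
\end{defi}

\subsection{Maps close to the identity}
Let $X_0$ be the vector field $\dot\xi_j=\pp_j$, $\dot\pp_j=\ell_j'(\xi_j)$. The next lemma allows its factors to run on very different time scales.

\begin{lem}\label{LmNearId}
There is $\eta_*>0$, depending only on $m$, with the following property. Let $0<\dt_j\le\dt_1$. Let $f$ preserve $\sum\sigma_j\dt_j^{-1}d\pp_j\wedge d\xi_j$, and let the $j$-th pair of components of $f-\mathrm{id}$ be that of $\dt_j(X_0+\mathcal E)$ on the cube of radius $4$. If $|\mathcal E|_{C^2}\le\eta_*$ and $\nu_0\dt_1\le\eta_*$, then $f$ has a hyperbolic fixed point at distance $O(|\mathcal E|)$ from $0$, and $f^{\nu_0}$ has a loop. Compact pieces of the invariant manifolds are $C^1$-close to those of $X_0$.
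\end{lem}

\begin{proof}
In the variables $\xi_j\pm\pp_j$, the linear part of the unperturbed map has multipliers $1\pm\dt_j$. Write the fixed point and its local invariant manifolds by Perron's summation formulas. In row $j$ the nonlinearity carries the factor $\dt_j$, and $\sum_{i\ge0}\dt_j(1-\dt_j)^i=\sum_{i\ge1}\dt_j(1+\dt_j)^{-i}=1$. So the Perron operators are contractions on bounded sequences, uniformly in the $\dt_j$. This gives the claims on the fixed point and the local manifolds.

Let $\nu$ be the multiple of $\nu_0$ nearest to $1/\dt_1$. Then $f^\nu$ is $C^2$-close to the product of the time-$(\dt_j/\dt_1)$ maps of the factors of $X_0$. This extends the estimate to compact pieces. Let $\tau_0(\xi_1,\pp_1)$ be the flow time of the first factor near its homoclinic orbit. On a fundamental domain put
\begin{equation}\label{EqTau}
\tau=(1-\chi)\tau_0+\chi\cdot(\tau_0\circ f^{-\nu}+1),
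\end{equation}
where $\chi=0$ near $\tau_0=0$ and $\chi=1$ near $\tau_0=1$. Extend it by $\tau\circ f^\nu=\tau+1$. Then $\tau$ is $C^2$-close to $\tau_0$. Multiply the symplectic form by $\dt_1$. Since $\dt_j/\dt_1\le1$, the field $X_\tau$ is $C^1$-close to $X_{\tau_0}$. The implicit function theorem now continues the loop of $X_0$, and local uniqueness gives the equivariance.
\end{proof}

\subsection{Weak vertices}
Here $P_0$ contributes nothing to the averaged system, so the whole potential is at our disposal.

\begin{pro}\label{PropWeak}
At a weak vertex there are wells $L_\pm$ such that, for each $\eta>0$, the Hamiltonian $K_v+W$ has an $\eta$-passage for some $\eta$-adapted $W$. By scaling, so does $K_v+\mu W$ for every $\mu>0$.
\end{pro}

\begin{proof}
Take small wells with $\ell_1=\frac12\xi^2+\frac13\xi^3$, and extend them to functions with small support. Their pullbacks to $\T_v$ are supported in tubes around closed lines of directions $g_\pm$. If $m\ge2$, choose these supports disjoint. Put $W_0=-L_+-L_-$. Its average along $g_\pm$ is $-L_\pm$ plus a constant on the cube, for every $m\ge1$.

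\emph{The families $\gamma_\pm$.} In a tube, choose the longitudinal coordinate so that the kinetic energy splits, and use it as time. At high longitudinal speed $\vv\asymp|\sE|^{1/2}$, the reduced Hamiltonian is $\vv^{-1}(K_{\Omega_\pm,v}+W_0)+O(\vv^{-3})$ up to a constant. So Lemma \ref{LmNearId} applies, with all $\dt_j$ equal, for $|\sE|\ge\sE_*$ of the appropriate sign. The fixed point is smooth in $1/\vv$, and the period is $\vv^{-1}(1+O(\vv^{-2}))$, with nonzero derivative. The orbits and their loops lie inside the tubes $\{|\xi|_\infty\le2\}$. Let $\sE_\pm\in\{\sE_*,-\sE_*\}$ be the end energies.

Some unstable orbits of $\gamma_+(\sE_+)$ leave the first tube transversally through $\xi_1=2$, at every longitude. Likewise some stable orbits of $\gamma_-(\sE_-)$ enter the second tube through $\xi_1=2$. Choose one of each, adjacent to the same component $\mathcal C$ of the complement of the tubes. For $m\ge2$ this complement is connected. For $m=1$, take the component at a crossing of the two lines $\xi_1=2$.

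\emph{The family $\gamma_0$.} In a small box in $\mathcal C$, take coordinates that diagonalize $K_v$ with signs $\sigma_0,\dots,\sigma_m$. Prescribe there the potential
$$C_1+\sigma_0C_2\xi_0^4-\textstyle\sum_{j\ge1}\sigma_j\ell_j(\xi_j).$$
For suitable constants, the oscillations along the $\xi_0$-axis cover all energies $|\sE|\le\sE_*+1$ and stay in the box. They are hyperbolic, and their period has nonzero derivative. Their return map is the time-one map of a function of the transverse energy, so it has a loop. Unstable orbits leave the box, and stable orbits enter it, through the face $\xi_1=2$.

\emph{The connections.} In $\mathcal C$ minus the box, choose two disjoint embedded regular arcs $q(t)$. The first smoothly joins the chosen unstable orbit of $\gamma_+(\sE_+)$ to a stable orbit of $\gamma_0(\sE_+)$. The second joins an unstable orbit of $\gamma_0(\sE_-)$ to the chosen stable orbit of $\gamma_-(\sE_-)$. Let $p(t)$ be the momentum of $\dot q(t)$. Along the arcs, prescribe the value $\sE_\pm-K_v(p)$ and the differential $-\dot p$ for the potential. These data are compatible, because $\frac d{dt}K_v(p)=\dot p\cdot\dot q$. Any smooth potential that extends all our prescriptions makes the two arcs heteroclinic orbits.

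To make them transverse, add $\lb\phi$, where $\phi\ge0$ vanishes on the arc, has positive normal Hessian along a short piece on which $K_v(p)\ne0$, and is supported near that piece. The tangent space to the unstable manifold then moves with velocity given by the form $\pm\int\phi''(\dt q,\dt q)\,dt$ on Jacobi fields. This form is definite modulo the flow direction. Indeed, a Jacobi field $\dt q=\beta(t)\dot q$ tangent to the energy level satisfies $\dot\beta K_v(p)=0$. So the intersection is transverse for small $\lb\neq0$.

Finally, approximate the potential by a trigonometric polynomial $W$. The estimates for $\gamma_\pm$ are uniform in $|\sE|\ge\sE_*$, and the remaining properties are open.
\end{proof}

\subsection{Strong vertices}
Here the potential $V$ is given, and only a small one may be added.

\begin{pro}\label{PropStrong}
At a strong vertex there are wells $L_\pm$ such that, for each $\eta>0$, there is an $\eta$-adapted $W$ for which
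$$G=\tfrac a2p_0^2+V(q_0)+\tfrac12\la\sB p,p\ra+\mu W(q_0,q)$$
has an $\eta$-passage for all small $\mu>0$.
\end{pro}

The proof takes up the rest of the section. Reversing the momenta conjugates the flows of $G$ and $-G$, so we may assume that $\la\sB^{-1}s,s\ra$ is positive in \eqref{EqDirections}. Let $\varsigma=\operatorname{sign}a$, and normalize so that $\varsigma V$ has its maximum $0$ at $q_0=0$. The symbol $o(1)$ refers to $\mu\to0$ unless we say otherwise.

\subsubsection{The pendulum and the wells}
Let $e=\frac a2p_0^2+V$. The pendulum rotates when $\varsigma e>0$. Let $\vv(e)$ be its speed at $q_0=\frac12$, and let $T(e)$ be the time between two successive visits to $\frac12+\Z$, for either sign of $e$. As $e\to0$ we have $T(e)\sim-\Lambda^{-1}\log|e|$, where $\Lambda$ is the exponent of the saddle, and this relation may be differentiated. For rotations $T=\int_0^1(2a(e-V))^{-1/2}dq_0$, so Jensen's inequality gives
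$$\kappa:=-T'/(aT^3)\ge1.$$

For $s=s_\pm$, the kinetic matrix of the segment $\Omega_\pm$ is $\sB+ass^t$. Choose linear coordinates $q$ in which $\sB$ is diagonal, $s=(s_1,0,\dots,0)$ with $s_1>0$, and $\sB+ass^t=c\operatorname{diag}(\sigma_j)$. By \eqref{EqDirections},
\begin{equation}\label{EqKappa}
\sB+a\kappa ss^t=\operatorname{diag}(\sigma_j\varkappa_j),\qquad\sigma_1=\varsigma,\quad c\le\varkappa_1\asymp\kappa,\quad\varkappa_j=c\ \ (j\ge2).
\end{equation}
Define $L_\pm$ in these coordinates, with $\ell_1=\frac12\xi^2\pm\frac13\xi^3$ and $\Xi=10/\rho_0$. The constant $\rho_0>0$ is small and depends only on $m$.

Let $\cL$ be the lattice of $\T_v$, and let $\cL'=\cL+\Z g_++\Z g_-$. Place the two wells disjointly in the torus $\{q_0=\frac12\}$ modulo $\cL'$, and extend them to a smooth function $L$ on it. On $0\le q_0\le1$ put $W_0=-\varphi(q_0)L(q)$, where $\varphi\ge0$ has integral one and is concentrated near $\frac12$. Extend $W_0$ by $\cL'$-periodicity. Let
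$$W=\sin^{12}(\pi q_0)\,W_1,$$
where $W_1$ is an $\cL'$-periodic trigonometric polynomial that is $C^{20}$-close to $W_0/\sin^{12}(\pi q_0)$. If $\varphi$ is concentrated enough and the approximation is good enough, then $W$ is $\eta$-adapted. Moreover, the Melnikov potential
$$M=-\int W(q_0(t),q+t\sB p)\,dt,\qquad q_0(0)=\tfrac12,$$
taken over one swing of the pendulum in either direction, satisfies
\begin{equation}\label{EqMelnikov}
|\vv M-L|_{C^3_q}\le\eta'\qquad\text{for }|p|\le C\vv.
\end{equation}
Here $\eta'$ is as small as we wish. It is chosen after $\rho_0$ and before $\mu$.

\subsubsection{The separatrix map}
Cut an orbit of energy $\sE$ at the moments when $q_0\in\Z$ or $p_0=0$. We only consider orbits that rotate or stay close to the separatrix, so each piece crosses $\{q_0\in\frac12+\Z\}$ once. Let $t(q_0,p_0)$ be the time from that crossing for the unperturbed pendulum. The values of $(q-t\sB p,p)$ at the beginning and at the end of the piece are its \emph{incoming} and \emph{outgoing} coordinates. We take limits if the piece is infinite. We denote both sets of coordinates by $(q,p)$, and put $e(p)=\sE-\frac12\la\sB p,p\ra$.

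\begin{lem}\label{LmSep}
For bounded $e$ and $p$, these are $C^3$ coordinates on the section, also across $e=0$. The \emph{kick}, from incoming to outgoing coordinates, is
$$(q,p)\mapsto(q-\mu\,\partial_pM,\ p+\mu\,\partial_qM)+O(\mu^2),$$
with the error in $C^3$ with respect to $(q,p,\sE)$. The \emph{drift}, from the outgoing coordinates of a piece to the incoming coordinates of the next, is
$$(q,p)\mapsto(q+T(e(p))\sB p,\ p).$$
This formula is exact for $\varsigma e>0$, and then the elapsed time is $T(e)+O(\mu)$ in $C^1$. For $\varsigma e<0$ the direction of $q_0$ is reversed, and the formula holds with an error that tends to zero in $C^1$ as $e\to0$.
\end{lem}

\begin{proof}
The functions $t$, $e+\frac12\la\sB p,p\ra$, $q-t\sB p$ and $p$ are symplectic coordinates, and the last three are constant when $\mu=0$. On a piece we have $|e|\le C\exp(-2\Lambda|t|)$, and the distance to the saddle is $O(\exp(-\Lambda|t|))$. In the normal form coordinates of the saddle one sees that each derivative in $e$ costs a factor $\exp(2\Lambda|t|)$, up to powers of $t$. Since $W$ vanishes to order $12$ at $q_0=0$, its derivatives of order at most $5$ in the new coordinates are $O(\exp(-\Lambda|t|))$.

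Take $t$ as time. The equations and their variational equations then have integrable coefficients of size $O(\mu)$. This gives the expansion of the kick and of the elapsed time. The end times of the piece have $j$-th derivatives $O(|e|^{-j})$, which is the same cost as above. So the boundary terms tend to zero with $e$, and the derivatives match across $e=0$.

If the cut is at $q_0\in\Z$, then $W=0$ there, the pendulum energy is exactly $e(p)$, and the drift is just the change of origin of $t$. If the cut is at $p_0=0$, then the pendulum energy is $e(p)+O(|e|^6)$, which gives the stated error.
\end{proof}

For $|e|\ge1$, divide $G$ by $|e|$ and the momenta by $|e|^{1/2}$. This replaces $V$ and $\mu$ by $V/|e|$ and $\mu/|e|$, and reduces matters to $|e|=1$. The scaled estimates below are therefore uniform as $|e|\to\infty$.

\subsubsection{The families $\gamma_\pm$}
Let $s=s_\pm$ and $\varsigma e^*>0$. Evaluate $T$, $\vv$ and $\varkappa_j$ at $e^*$, and put
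$$p^*=\sB^{-1}s/T,\qquad\sE=e^*+\tfrac12\la\sB p^*,p^*\ra.$$
The derivative $d\sE/de^*=1+a\kappa\la\sB^{-1}s,s\ra$ has sign $\varsigma$. So $\sE$ increases from $0$ to $\infty$ with $|e^*|$.

Let $f$ be the drift, then the translation by $-s$, then the kick. Modulo $\cL'$ this is the return map. On $\T_v$ the return map is a fixed power $f^{\nu_0}$. At $p^*$, the derivative of $T(e(p))\sB p$ is $T$ times the matrix \eqref{EqKappa}. Let $\xi$ be the coordinates of the well, and put
$$p_j=p_j^*+\sigma_j\pi_j\pp_j,\qquad\pi_j=\sqrt{\frac\mu{\vv T\varkappa_j}},\qquad\dt_j=\sqrt{\frac{\mu T\varkappa_j}\vv},\qquad\rho=\frac{s_1\pi_1}{T|e^*|}\asymp\sqrt{\frac\mu{|e^*|}}.$$
We keep $|e^*|\ge e_\mu$, where $e_\mu\asymp\mu$ is the largest value of $|e^*|$ at which $\rho=\rho_0$. On this range $\dt_1=o(1)$ uniformly. For bounded $\pp$ we have
\begin{equation}\label{Eqw}
w:=(1-e/e^*)/\rho=\pp_1+o(1).
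\end{equation}

By \eqref{EqMelnikov}, the kick adds $\dt_j(\ell_j'(\xi_j)+O(\eta')+o(1))$ to $\pp_j$ and $o(\dt_j)$ to $\xi_j$. The linear part of the drift adds $\dt_j\pp_j$ to $\xi_j$. Its nonlinear part is $o(\dt_j)$, except for $j=1$ when $\rho$ stays away from zero. In that case $e^*\to0$, and the asymptotics of $T$ show that the drift adds
\begin{equation}\label{EqLog}
\frac{\dt_1}\rho\log\frac1{1-\rho w}\,(1+o(1))+o(\dt_1)
\end{equation}
to $\xi_1$. On the cube of radius $4$ these estimates hold in $C^2$. Thus Lemma \ref{LmNearId} applies, with $|\mathcal E|_{C^2}\le C_m\rho_0+O(\eta')+o(1)$. This fixes $\rho_0$, and gives the orbits $\gamma_\pm$, their loops and property (3). Let $\sE_\pm>0$ be the energies at $|e^*|=e_\mu$.

To check the twist, regard the fixed point as a function of its pendulum energy $e$. It solves $\partial_qM=O(\mu)$ and $T(e)\sB p=s+O(\mu)$, with errors in $C^1$. So $dq/de$ and $dp/de$ are $O(|T'|)$, and
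\begin{equation}\label{EqTwist}
\frac d{de}(\text{period})=T'(e)(1+O(\mu))\ne0.
\end{equation}

\subsubsection{Reaching the separatrix}
The tori $\cT_p=\{q_0=p_0=0,\ p=\mathrm{const}\}$ are invariant. On the section, $W^s(\cT_p)$ is given by $p=\mathrm{const}$ in outgoing coordinates, and $W^u(\cT_p)$ by $p=\mathrm{const}$ in incoming coordinates. We write $\mathcal O\to\mathcal O'$ if $W^u(\mathcal O)$ and $W^s(\mathcal O')$ have a transverse intersection.

\begin{lem}\label{LmLand}
We have $\gamma_+(\sE_+)\to\cT_{p_+}$ and $\cT_{p_-}\to\gamma_-(\sE_-)$ for some $p_\pm$ such that the direction of $\sB p_\pm$ tends to that of $s_\pm$ as $\mu\to0$.
\end{lem}

\begin{proof}
We treat $\gamma_+$. The other case follows by reversing time and the sign of $\xi$. Now $\rho=\rho_0$, $|e^*|\asymp\mu$, $T\to\infty$, $\dt_1\asymp1/T$, and $\dt_j/\dt_1\to0$ for $j\ge2$.

Take a point of the unstable manifold with $\xi_1=1$, with $\pp_1$ close to $\sqrt{5/3}$, and with the other coordinates small. Join it to its image by a short arc $c(t)$, $0\le t\le1$, in that manifold. Continue the arc by $c(t+1)=f(c(t))$ until the first time when $w=1/\rho$, or $\xi_1=\Xi$, or one of the coordinates with $j\ge2$ reaches $\pm1$. Until then, each step satisfies
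$$w'-w\ge\tfrac12\dt_1\ell_1'(\xi_1')\ge\dt_1,\qquad0<\xi_1'-\xi_1\le\frac{2\dt_1}\rho\log\frac1{1-\rho w}.$$
So there are $O(1/\dt_1)$ steps, and every drift has $e/e^*=1-\rho w\ge\rho\dt_1$. In particular $T(e)\le2T$, and the coordinates with $j\ge2$ move by $O(\dt_j/\dt_1)=o(1)$ in total. By convexity, $\ell_1(\xi_1')-\ell_1(\xi_1)\le\ell_1'(\xi_1')(\xi_1'-\xi_1)$. Summing, we obtain a lower Riemann sum of an increasing function, so
$$\ell_1(\xi_1)\le1+\frac4\rho\int_0^{1/\rho}\log\frac1{1-\rho w}\,dw=1+\frac4{\rho^2}.$$
Hence $\xi_1<\Xi$. The arc therefore ends with $w=1/\rho$, that is, with $e=0$. Its endpoint lies in some $W^s(\cT_{p_+})$, and $T\sB p_+\to s_+$.

For transversality, use the quadratic form $\mathcal Q=\sum\sigma_j\,dq_j\,dp_j$ along the backward orbit of the endpoint. A drift adds $\la\operatorname{diag}(\sigma_j)\mathcal D\,dp,dp\ra$ to $\mathcal Q$, where
$$\mathcal D=T(e)\sB-T'(e)\,\sB p\,(\sB p)^t.$$
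We have $\sigma_1\mathcal D_{11}\sim|T'(e)|(\sB p)_1^2\gg T$. For $j\ge2$ we have $|T'(e)|(\sB p)_j^2=O(1)$, because $|T'(e)|=O(T/\mu)$ and $p_j^2=O(\mu/T)$. So a drift adds at least $cT|dp|^2$. All the $\ell_j''$ exceed $\frac12$ along the orbit, so the following kick adds at least $c\mu|dq|^2-C\mu|dp|^2$. Thus $\mathcal Q$ increases strictly under $f$. It tends to zero in the past on vectors tangent to the unstable manifold, so it is positive on them at the endpoint. It vanishes on $\{dp=0\}$. Hence the two tangent spaces are transverse.
\end{proof}

\subsubsection{The ladder and the family $\gamma_0$}
Now fix a small $\mu$, and let $\sE$ range over an interval of small positive energies that contains $\sE_\pm$. For $s$ near $[s_-,s_+]$ put
$$p(s)=\big(2\sE/\la\sB^{-1}s,s\ra\big)^{1/2}\,\sB^{-1}s,$$
so that $e(p(s))=0$. We use only the tori $\cT_{p(s)}$, and we need two facts about them.

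(a) \emph{If $|p-p'|\le c\mu$, then $\cT_p\to\cT_{p'}$.} Indeed, fix the incoming momentum $p$. By \eqref{EqMelnikov}, the outgoing momentum is a diffeomorphic function of $q$ near the center of a well, and its image contains the ball of radius $c\mu$ around $p$.

(b) \emph{If $\mathcal O\to\cT_{p(s)}\to\mathcal O'$, then $\mathcal O\to\mathcal O'$.} To see this, let $\Delta\in\R^m$ be large, with direction near that of $s$. The equation $T(e(p))\sB p=\Delta$ is equivalent to
$$p=\sB^{-1}\Delta/T(e),\qquad\sE=e+\la\sB^{-1}\Delta,\Delta\ra/(2T(e)^2).$$
For each sign of $e$ it has a unique solution $p=\mathfrak p(\Delta)$ with $e$ small. As $\Delta$ tends to infinity in the direction of $s$, we have $\mathfrak p(\Delta)\to p(s)$ and
$$d\mathfrak p=\frac1T\Big(\sB^{-1}+\frac{T'pp^t}{T-T'\la\sB p,p\ra}\Big)=O(1/T)\to0.$$
By transversality, a piece of $W^u(\mathcal O)$ is a graph $q=\phi(p)$ near $p(s)$ in outgoing coordinates. Likewise a piece of $W^s(\mathcal O')$ is a graph $q=\tilde\phi(p)$ in incoming coordinates. Choose the sign of $e$ according to whether the two pieces cross the section in the same direction or not. The drift joins them when
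$$p=\mathfrak p\big(\Delta+\tilde\phi(p)-\phi(p)\big),$$
up to the error in Lemma \ref{LmSep}, where $\Delta$ lies in a fixed coset of the lattice $\cL\cap\{q_0=0\}$. Choose such a $\Delta$ large, with direction close to that of $s$. Then the right side is a contraction. Its fixed point is nondegenerate, which proves (b).

Next take $(1,\Delta)\in\cL$ with $\Delta$ large and nearly parallel to $s_+$, and consider the return map in this class. In incoming coordinates, take a graph over a small cube at the center of the well that is $C^1$-close to $\{p=p(s_+)\}$. The kick turns it into a graph over a ball of momenta of radius $c\mu$. The drift, written as $p=\mathfrak p(\Delta+q'-q)$, turns this into a graph of the original kind. This graph transform is a contraction when $\Delta$ is large, and so is the one for the inverse map.

We obtain a family of hyperbolic periodic orbits $\gamma_0(\sE)$. Their local invariant manifolds are $C^1$-close to the transverse pieces of $W^{u}(\cT_{p(s_+)})$ and $W^s(\cT_{p(s_+)})$ found in (a). Hence $\gamma_0\to\cT_{p(s_+)}\to\gamma_0$. By (b), applied with a longer jump, $\gamma_0$ has a transverse homoclinic orbit. The computation \eqref{EqTwist} applies with $\Delta$ in place of $s$ and gives the twist.

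Finally, at energy $\sE_\pm$, join $p_\pm$ to $p(s_+)$ by finitely many steps of size at most $c\mu$ through points $p(s)$. Lemma \ref{LmLand}, (a) and (b) give $\gamma_+(\sE_+)\to\gamma_0(\sE_+)$ and $\gamma_0(\sE_-)\to\gamma_-(\sE_-)$. This proves Proposition \ref{PropStrong}. \qed

\section{Joining the segments and proof of Theorem \ref{ThmChain}}\label{SProof}

\subsection{The perturbation}
Start from any polynomial $P_0$. Choose the polygon of Lemma \ref{LmPath}, and adjust $P_0$ as explained after that lemma. Then make the following choices, in this order:
\begin{enumerate}
\item the wells at all vertices (Propositions \ref{PropWeak} and \ref{PropStrong});
\item the potentials $Z^0_y$ on all segments (Lemma \ref{LmInterp});
\item a number $\eta$ as in Proposition \ref{PropEdge}, much smaller than the isolating neighborhoods of the models used there;
\item the $\eta$-adapted polynomials $W_v$.
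\end{enumerate}
Let $\chi_v(y)$ be a cutoff that equals $1$ near $v$ and has small support. Choose a smooth function $Q$ such that, on each segment,
$$Q(x,y)=\Big(1-\sum_v\chi_v(y)\Big)Z_y^0(q)+\sum_v\chi_v(y)W_v(x).$$
This is possible because the polygon is embedded. By approximation and Lagrange interpolation, there is a polynomial $\tilde Q$ with $\|\tilde Q-Q\|<\eta/2$ and $\tilde Q(\cdot,v)=W_v$ at every vertex. Put
$$P_*=P_0+\mu\tilde Q.$$
The polynomial $\tilde Q$ does not depend on $\mu$, so $P_*\to P_0$ in $\cX$ as $\mu\to0$. These $P_*$ therefore form a dense set. Fix a small $\mu$. We construct the chain for $P$ near $P_*$ and all small $\eps$.

\subsection{The chain}
On a segment, apply Proposition \ref{PropEdge} with $P_1=P_0+\mu Q$. A nonzero mode of $P_0$ can be resonant only at an endpoint. A mode of $W_v$ outside $\Pi^\perp$ is resonant only at $v$. In both cases the zero of $k\cdot\omega$ is simple, so Lemma \ref{LmNFEdge} applies. We obtain linked blocks along the segment, up to distance $R\sqrt\eps$ from its ends. Some of their core tori lie in each $\T^n\times U_i$.

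At a vertex, the Hamiltonian $G=K_v+[P_*]_v$ has an $\eta$-passage. On the zero level of $\sI+G$, a section to any of its periodic orbits gives a model, after a translation of $\sI$. Here $\sI=-\sE$, and $\theta$ advances by the return time, so the twist is the derivative of the period up to sign. Truncate the families $\gamma_\pm$ at a large value of $|\sE|$, and cover the three families by the cores of finitely many models. By Lemma \ref{LmNFVertex} and Proposition \ref{PropBlock}, they give blocks for all $P$ in a neighborhood of $P_*$ and all small $\eps$. Consecutive blocks in one family are linked by (L1).

Each transverse heteroclinic orbit of $G$ gives, for $\sI+G$, a transverse connection between two model annuli of the form $(\theta,\sI)\mapsto(\theta+\beta(\sI),\sI)$. It persists, and it maps a KAM curve to an essential curve. This is a link of type (L2).

It remains to join the vertices to the segments. On $\gamma_\pm(\sE)$ the momentum oscillates by $O(|\sE|^{-1/2})$, and the mean velocity is parallel to $g_\pm$. So the momentum is within $O(|\sE|^{-1/2})$ of the ray tangent to $\Omega_\pm$. By Definition \ref{DefPassage}(3), the position is within $\eta$ of the center of the well. Hence, if the truncation energy is large in terms of $R$ and $\mu$, a thin layer of the last vertex block lies in the isolating neighborhood of a segment block, over its core. Its tori are homotopic to the torus $\Pi/(\Pi\cap\Z^n)$, so they are essential in that block. This gives a link (L1).

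All these links come from strict estimates, so they persist. Going once around the polygon gives the transition chain. \qed

\appendix

\section{Normally hyperbolic annuli near a model}\label{AppNHIM}

We use two standard results.

\emph{Invariant manifolds} \cite{HPS}. Let a smooth map have a compact normally hyperbolic invariant manifold, along which tangent vectors grow subexponentially, and let $k$ be fixed. Every $C^k$ map that is sufficiently $C^1$-close to it has a nearby $C^k$ invariant manifold. This manifold is the maximal invariant set in a fixed neighborhood, and its strong fibers form $C^{k-1}$ families. The bounds depend only on a $C^k$ bound for the map.

\emph{The twist theorem} (Moser and R\"ussmann, see \cite{He}). An exact symplectic annulus map that is sufficiently $C^5$-close to a smooth integrable twist map has an invariant graph with minimal dynamics near each unperturbed circle.

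\begin{proof}[Proof of Proposition \ref{PropBlock}]
Pass to a cover on which $\theta$ has period between $1$ and $2$. The rotated models then form a compact family, with a common annulus and common fibers. Cut off the perturbation near $|\sI|=6\eta_1$ and apply the first result. By interpolation, the annulus and the map on it are $C^5$-close to those of the model, and the fibrations are $C^2$-close.

Where the cutoff is inactive the map is exact symplectic, so the twist theorem gives invariant graphs. Let $N$ be bounded by two of them in $4\eta_1<|\sI|<5\eta_1$. The annulus $N$ and its fibers do not depend on the cutoff. By uniqueness, they and the KAM curves descend from the cover. This proves (1) and (2).

For fixed large $k$, the iterates $F^{\pm k}$ are $C^1$-close to integrable maps with twist $\asymp k$. They preserve the order on any invariant graph, so such a graph has slope $O(1/k)$. This proves (B1).

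A transverse homoclinic orbit gives (H1) by the implicit function theorem. Given a loop, apply \eqref{EqTau} first to $\Phi_0$. This gives a function $\tau$ that does not depend on $\theta$. For small $|\sI|$, the system \eqref{EqLoop} for $\Phi_0$ is then nondegenerate, because it is so for $f_0$. Applying \eqref{EqTau} to $\Phi$ and using the implicit function theorem gives (H2).

In both cases $\psi_t$ is $C^1$-close to a map $(\theta+\beta_t(\sI),\sI)$. Invariant graphs have small slope, so (B3) follows. For (B4), apply the invariant manifold theorem with $k=12$, treating the parameters $\lb_i$ as additional neutral variables.
\end{proof}

\section{Construction of global diffusion orbits}\label{AppOrbit}

We use three known results.
\begin{itemize}
\item \emph{The inclination lemma} \cite{Sa,GLS}. If an $m$-disc meets $W^s(N)$ transversally at a point of $W^s(z)$, then its $k$-th iterate contains a disc whose $C^1$ distance to $W^u_{loc}(F^kz)$ tends to zero.
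\item \emph{Birkhoff's theorem} \cite{He,M82}. For an area preserving twist map, let an invariant open annulus contain a neighborhood of one end and miss a neighborhood of the other. Then its frontier is an invariant graph.
\item \emph{Bates' theorem} \cite{Ba}. The critical values of a $C^{1,1}$ function of two variables have measure zero.
\end{itemize}

\subsection{Local connections}
Let $O\subset H^{-1}(E)$ be open and forward invariant. For a block $N$, let $A=A(O)$ be the closure of
$$A^\circ=\{z\in\operatorname{int}N:\ W^s(z)\cap O\ne\emptyset\}.$$
The set $A^\circ$ is open and forward invariant. By Poincar\'e recurrence, $F(A)=A$, and the recurrent points of $A^\circ$ are dense in $A$.

\begin{lem}\label{LmLambda}
Let $z\in A$.
\begin{enumerate}
\item If $W^u(z)$ meets $W^s(N')$ transversally at a point of $W^s(z')$, with $z'\in\operatorname{int}N'$, then $z'$ belongs to the set $A$ of the block $N'$.
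\item If $D(z,\cdot)$ takes both signs on an interval, then $\psi_t(z)\in A$ for some $t$ in that interval.
\end{enumerate}
\end{lem}

\begin{proof}
By the inclination lemma, compact discs in $W^u(z)$ are $C^1$-limits of discs contained in $O$ when $z\in A^\circ$ is recurrent. By density this holds for all $z\in A$, and (1) follows. For (2), solve \eqref{EqLoop} with an approximating disc in place of $W^u(z)$. The resulting function $D$ is close to $D(z,\cdot)$, so it has a zero. There the disc meets the stable fiber of a point close to $\psi_t(z)$. Now pass to the limit.
\end{proof}

\begin{lem}\label{LmCross}
Let the block be unobstructed, and let $\Gamma\subset A$ be an invariant graph in $\{|\sI|<3\}$. Then $A$ contains a continuum with points on both sides of $\Gamma$.
\end{lem}

\begin{proof}
The rotation number is irrational, since (O1) fails. In type (H1), the function $B$ is not constant, since (O3) fails. So $j$ takes both signs, and $\psi_t(\Gamma)\subset A$ is the required continuum. Assume from now on that the type is (H2).

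\emph{Step 1: an invariant barrier.} Let $g$ be the circle map induced by $F$ on $\Gamma$, and let $\sT(\theta,t)=(g^\nu\theta,t+1)$. Extend $D$ and $\psi$ to $\Gamma\times\R$ by equivariance. Let $\sigma$ be a primitive of $(F^\nu)^*I\,d\theta-I\,d\theta$. The path that defines $S(F^\nu z,t+1)$ is the $\Phi^\nu$-image of the path that defines $S(z,t)$. By exactness,
$$B\circ\sT-B=\beta(z)-\beta(\psi_tz),\qquad\beta=u\circ\theta\circ F^\nu-u\circ\theta-\sigma.$$
The function $\beta$ is Lipschitz, and it is constant on $\Gamma$. Hence $B\circ\sT-B=O(|j|)$. Also, $j\circ\sT$ and $j$ have the same sign and comparable size.

Choose $\chi(t)\ge0$ supported in $(-1,1)$ with $\sum_i\chi(t-i)=1$, and put
$$\hat B=\sum_i(\chi B)\circ\sT^{-i},\qquad\hat\jmath=\sum_i(\chi j)\circ\sT^{-i}.$$
These functions are $\sT$-invariant and locally Lipschitz, and $\hat B=B$ at the zeros of $j$. On a compact set we have $\hat\jmath\,\partial_\theta\hat B\ge c\hat\jmath^{\,2}$ and $\partial_t\hat B=D+O(|\hat\jmath|)$ almost everywhere. So, for a large constant $C$, the continuous field $X=(C\hat\jmath,D)$ satisfies there
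\begin{equation}\label{EqLyap}
d\hat B(X)\ge\tfrac12(\hat\jmath^{\,2}+D^2)\quad\text{a.e.}
\end{equation}
By invariance, $\hat B$ attains its minimum $b$ on a set $\cM$, and $X=0$ on $\cM$ by \eqref{EqLyap}. The minimum of $B(\cdot,t)$ is attained at a zero of $j$, so $b=\min B$.

\emph{Step 2: every component of $\cM$ is compact and does not project onto $\Gamma$.} Let $\mathcal K$ be the minimal set of $g$. Suppose that the projection of a continuum in $\cM$ has an interior point in $\mathcal K$. Then it contains a two-sided accumulation point of $\mathcal K$. Take a small nontrivial subcontinuum through a point over it. This subcontinuum is not vertical, since (O2) fails. So it projects onto an arc whose interior meets $\mathcal K$. After applying a power of $\sT$, we obtain (O3), a contradiction.

Thus every continuum in $\cM$ projects to a point or into a closed gap of $\mathcal K$. Suppose that a component is unbounded, say upwards. Then it contains continua $C_i$ that cross the strips $i\le t\le i+1$, for all large $i$, and that lie over one point or one closed gap. The lengths of the iterates of a gap tend to zero. So the sets $\sT^{-i}C_i$ accumulate on a vertical segment in $\cM\subset\{D=0\}$. This is (O2), again a contradiction.

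\emph{Step 3: a disc of index one.} By Step 2 there is a relatively compact open set $U$, lying over a proper arc of $\Gamma$, that meets $\cM$ and whose boundary does not. In the coordinates $(\Theta,t)$, the function $B$ is $C^{1,1}$ with gradient $(j,D)$. By Bates' theorem, there is $b'$ with $b<b'<\min_{\partial U}\hat B$ such that $X\ne0$ on $\{\hat B=b'\}$. Mollify $\hat B$. By \eqref{EqLyap}, the level $b'$ of the mollified function in $U$ contains a smooth Jordan curve transverse to $X$. It bounds a disc $\Delta$, and $(\hat\jmath,D)$ has winding number one on $\partial\Delta$.

\emph{Step 4: the continuum.} Let $\mathcal Z$ be the set of points in every neighborhood of which $D$ takes both signs. Suppose that $D$ changes sign on no vertical of some rectangle. Since (O2) fails, each vertical then has a definite sign. This sign is locally constant, so the interior of the rectangle misses $\mathcal Z$. Consequently every point of $\mathcal Z$ is a limit of short verticals on which $D$ changes sign. Lemma \ref{LmLambda} gives $\psi(\mathcal Z)\subset A$.

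Let $\tilde D=\pm\operatorname{dist}(\cdot,\mathcal Z)$, with the local sign of $D$. It is continuous, and its zero set is $\mathcal Z$. By a linear homotopy, $(\hat\jmath,\tilde D)$ has winding number one on $\partial\Delta$.

We claim that some component of $\mathcal Z\cap\Delta$ contains boundary points with both signs of $\hat\jmath$. Otherwise $\mathcal Z\cap\Delta$ splits into two disjoint compact sets, which contain the boundary points with $\hat\jmath>0$ and with $\hat\jmath<0$ respectively. Extend $\hat\jmath|_{\partial\Delta}$ to a continuous function on $\Delta$ that is positive on the first set and negative on the second. Together with $\tilde D$ it gives a map without zeros on $\Delta$, which contradicts the winding number. The image under $\psi$ of the component in the claim is the required continuum.
\end{proof}

\subsection{Global connecting orbits}
\begin{proof}[Proof of Theorem \ref{ThmOrbit}]
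Suppose that $A$ contains an essential simple closed curve of the core, and let $A_0$ be the component of $A$ containing it. The curve meets its image, so $A_0$ is invariant. Suppose that $A_0\subset\{\sI<2\}$. Apply Birkhoff's theorem to the component of $\operatorname{int}N\setminus A_0$ adjacent to the upper boundary. It gives an invariant graph $\Gamma\subset A_0$ in $\{|\sI|<3\}$ with no point of $A_0$ above it. The continuum of Lemma \ref{LmCross} meets $\Gamma$, so it lies in $A_0$. This is a contradiction.

Thus $A_0$ reaches $\sI=2$, and in the same way it reaches $\sI=-2$. It therefore meets every core torus. By minimality, $A$ contains the trace on $N$ of every core torus.

A link (L1) passes an essential curve to the set $A$ of the next block, because the orbits through a stable fiber do not depend on the section. A link (L2) does so by Lemma \ref{LmLambda}. Hence, if $A(O)$ contains the trace of one core torus of the chain, then the sets $A(O)$ contain the traces of all of them.

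Let $\mathcal U_1,\mathcal U_2,\dots$ be the given open sets, with core tori $\cT_i\subset\mathcal U_i$. Let $O_1$ be the forward orbit of $\mathcal U_1\cap H^{-1}(E)$, and let $O_{i+1}$ be the forward orbit of $O_i\cap\mathcal U_{i+1}$. Clearly $A(O_1)$ contains the trace of $\cT_1$. If $A(O_i)$ contains the trace of $\cT_i$, then it contains that of $\cT_{i+1}$. An orbit asymptotic to a recurrent point near $\cT_{i+1}$ enters $\mathcal U_{i+1}$. So $A(O_{i+1})$ also contains the trace of $\cT_{i+1}$. By induction all the $O_i$ are nonempty, which is the theorem.
\end{proof}

\section{The proof of genericity}\label{AppGen}

\subsection{Thin sets}
\begin{defi}
A set $\mathfrak T\subset C^{20}$ is \emph{thin} if there are $k\ge0$, functions $\phi_1,\dots,\phi_{k+2}\in C^{20}$, a bounded map $d:\mathfrak T\to\R^k$ and a constant $C$ such that
\begin{equation}\label{EqThin}
|\lb|\le C\big(|d(\tilde H)-d(H)|+\|\tilde H-H-\lb\cdot\phi\|\big)\qquad\text{for all }H,\tilde H\in\mathfrak T,\ \lb\in\R^{k+2}.
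\end{equation}
\end{defi}

\begin{lem}\label{LmThin}
If $\mathfrak T$ is thin and $0<\eps_1<\eps_2$, then the set of $P\in\cX$ such that $h+\eps P\in\mathfrak T$ for some $\eps\in[\eps_1,\eps_2]$ is nowhere dense.
\end{lem}

\begin{proof}
The inequality \eqref{EqThin} survives, with $2C$ in place of $C$, when the $\phi_i$ are replaced by sufficiently close polynomials. It also passes to the closure of the graph of $d$.

Suppose that $P$ is interior to the closure of the set in question. Then for each small $\lb\in\R^{k+2}$ there are $\eps(\lb)\in[\eps_1,\eps_2]$ and $d(\lb)$ such that $\big(h+\eps(\lb)(P+\lb\cdot\phi),\,d(\lb)\big)$ lies in the closure of the graph. By \eqref{EqThin},
$$\eps_1|\tilde\lb-\lb|\le C'\big(|d(\tilde\lb)-d(\lb)|+|\eps(\tilde\lb)-\eps(\lb)|\big).$$
So a ball in $\R^{k+2}$ is a Lipschitz image of a subset of $\R^{k+1}$. This is impossible.
\end{proof}

To prove Theorem \ref{ThmGen}, it now suffices to cover the obstructed Hamiltonians by countably many thin sets. The pairs formed by a Hamiltonian and a witness of its obstruction form a separable metric space. Here a witness is a point, an arc or a graph, together with discrete data such as a rational rotation number or an interval with rational endpoints. So it is enough to prove \eqref{EqThin} for the pairs close to a given one.

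Our $\phi_i$ will be linearly independent. We may then assume that $\lb$ and
$$R=\tilde H-H-\lb\cdot\phi$$
are small. Indeed, \eqref{EqThin} is trivial unless $\|R\|$ is much smaller than $|\lb|$, and in that case $|\lb|\le C\|\tilde H-H\|$. By (B4), the effect of $R$ on all the objects of the block is $O(\|R\|)$.

We shall use \eqref{EqStokes} for paths in the level $\{H+\lb\phi=E\}$. Along a piece of orbit, its last term is $-\int\phi\,dt$. The possible change of sign made after \eqref{EqdS} plays no role.

\subsection{Comparing the barrier functions of two systems}
We begin with (O3), which is the main case. Fix $H_0$, a graph $\Gamma_0$ and an arc $\cI$ as in (O3). Choose five points $z_1,\dots,z_5$ of the minimal set in $\cI$, on distinct orbits. The sets
$$\{\mathsf x(z_i,t):\ D(z_i,t)=0,\ |t|\le1\}$$
are compact. Their orbits are mutually disjoint and accumulate only on $\cN$. So there are smooth $\phi_i\ge0$, vanishing near $\cN$, such that $\phi_i$ has integral at least $2$ on the orbits of the $i$-th set and vanishes near those of the other four.

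By continuity, there are arcs $\cI_i\subset\cI$ around the $z_i$ with the following property, for all $(H,\Gamma)$ close to $(H_0,\Gamma_0)$. If $z\in\Gamma$ lies over $\cI_i$ and $D(z,t)=0$, then along the orbit of $\mathsf x(z,t)$
\begin{equation}\label{EqBump}
m_i:=\int\phi_i\,dt\ge1,\qquad\int\phi_{i'}\,dt=0\quad(i'\ne i).
\end{equation}
Every orbit on $\Gamma_0$ accumulates on the whole minimal set. By compactness there is $n_0$ such that every orbit enters every $\cI_i$ within $n_0$ steps. This remains true for the circle maps of nearby $(H,\Gamma)$.

Let $\mathfrak h(\theta,\theta')$ be the generating function of $F$, normalized to vanish at a fixed pair of angles. Let $g$ be the lifted circle map on $\Gamma=\{I=u'\}$. There are constants $c$ and $\alpha$ such that
\begin{equation}\label{EqSub}
u(\theta+1)=u(\theta)+c,\qquad u(\theta')-u(\theta)\le\mathfrak h(\theta,\theta')+\alpha
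\end{equation}
for $\theta'$ near $g\theta$, with equality at $\theta'=g\theta$. Indeed, the derivative of $\mathfrak h(\theta,\theta')-u(\theta')$ in $\theta'$ is $\partial_2\mathfrak h(\theta,\theta')-\partial_2\mathfrak h(g^{-1}\theta',\theta')$, and by the twist condition it has the sign of $\theta'-g\theta$. Put $b=\min B$ and
$$d=(c,\alpha,b)\in\R^3.$$

\begin{lem}\label{LmKey}
Let $(H,\Gamma)$ and $(\tilde H,\tilde\Gamma)$ be close to $(H_0,\Gamma_0)$, and let both satisfy \textup{(O3)} on $\cI$. Then $|\lb|\le C\sigma$, where $\sigma=|\tilde d-d|+\|R\|$.
\end{lem}

\begin{proof}
Let $w(\theta)=\tilde u(\theta)-u(\theta)-(\tilde c-c)\theta$. This function is periodic, and we normalize it by $\min w=0$. The $\phi_i$ vanish near $\cN$, so $|\tilde{\mathfrak h}-\mathfrak h|\le C\|R\|$. At the pair $(\theta,g\theta)$, subtract the equality in \eqref{EqSub} for $u$ from the inequality for $\tilde u$. We get
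$$w(g\theta)\le w(\theta)+C\sigma.$$
Start from a minimum point of $w$ and iterate at most $n_0$ times. We find $\theta\in\cI_i$ with $w(\theta)\le C\sigma$. Since $w\ge0$ and $w'$ is uniformly Lipschitz, we have $w'^2\le Cw$. Hence
\begin{equation}\label{EqSquare}
w(\theta)\le C\sigma,\qquad|\tilde u'(\theta)-u'(\theta)|^2\le C\sigma.
\end{equation}

By (O3), there is $t$ with $B(\theta,t)=b$ and $D=0$. At this point $j=0$, that is, $J=u'(\Theta)$. Evaluate $\tilde B$, $\tilde S$ and $\tilde\Theta$ at the same $(\theta,t)$. Since $u$ is $C^{1,1}$,
$$\tilde B-B=w(\theta)-w(\tilde\Theta)+\big[\tilde S-S-J(\tilde\Theta-\Theta)\big]+O\big(\sigma+|\tilde\Theta-\Theta|^2\big).$$

We expand the bracket to first order in $I$, $\lb$ and $R$. The term in $I$ vanishes by \eqref{EqdS}. The term in $R$ is $O(\sigma)$. For the term in $\lb$, replace the path that defines $S$ by one that follows a long piece of the homoclinic orbit, and is completed near $\cN$ by short pieces of fibers and by orbits in $\cN$. The integral is the same, because the flow saturations of the fibers are isotropic. Near $\cN$ nothing depends on $\lb$, and the $X_\tau$-arc has zero length. So \eqref{EqStokes} gives
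$$\partial_{\lb_{i'}}S-J\,\partial_{\lb_{i'}}\Theta=-\int\phi_{i'}\,dt.$$
By \eqref{EqSquare}, all second order terms are $O(\sigma+|\lb|^2)$. Using \eqref{EqBump} and $w(\tilde\Theta)\ge0$, we obtain
$$\tilde b\le\tilde B(\theta,t)\le b-m_i\lb_i+C(\sigma+|\lb|^2).$$
Since $|\tilde b-b|\le\sigma$, it follows that $\lb_i\le C(\sigma+|\lb|^2)$. Exchanging the two systems gives the same bound for $-\lb_i$. As $\lb$ is small, the lemma follows.
\end{proof}

This is \eqref{EqThin} with $k=3$ and five functions.

\subsection{The other obstructions}
These are handled as in the Kupka--Smale theorem. Suppose that an obstruction implies $\mathcal F(H,d)=0$, where $d\in\R^k$ and $\mathcal F$ takes values in $\R^{k+2}$ and is $C^2$ in the sense of (B4). If the matrix $\partial_\lb\mathcal F$ is invertible at the given pair, then Taylor's formula gives \eqref{EqThin} near it.

\subsubsection{Obstruction \textup{(O2)}}
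Let $d=z\in\R^2$ in a local chart, and let $\mathcal F=(D(z,t_i))_{i=1}^4$, for four interior points $t_i$ of the interval. Since $z$ is not periodic, the four homoclinic orbits are distinct. Choose $\phi_i$ supported near a point of the past of $\mathsf x(z,t_i)$, away from $\cN$ and from the other three orbits. Choose its differential so that, to first order, the orbit arrives displaced by $\lb_iX_\tau$. The change of the function $\tau$ has no first order effect, because $D(z,\cdot)$ vanishes near $t_i$. So $\partial_\lb\mathcal F=-\mathrm{id}$.

\subsubsection{Obstruction \textup{(O1)} with a degenerate periodic point}
Let the rotation number be $l_1/l_2$ in lowest terms, and let $\theta_0$ be a periodic point on the graph. By \eqref{EqSub}, its orbit minimizes the action locally. So it has no conjugate points, and $F^{l_2}$ has a local generating function $\mathfrak h_{l_2}$. The function $\Psi(\theta)=\mathfrak h_{l_2}(\theta,\theta+l_1)$ has a local minimum at $\theta_0$. If $\Psi''(\theta_0)>0$, then the periodic orbit is hyperbolic \cite{MM}. Otherwise $\mathcal F=(\Psi',\Psi'',\Psi''')$ vanishes at $d=\theta_0$.

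The number $\Psi(\theta)$ is, up to a constant, the integral of $y\,dx$ over a piece of orbit $\gamma_\theta$ closed by a vertical segment of $N$ of length $|\Psi'(\theta)|$. By \eqref{EqStokes}, again up to a constant,
$$\partial_\lb\Psi(\theta)=-\int_{\gamma_\theta}\phi\,dt+\beta(\theta)\Psi'(\theta),$$
where $\beta$ comes from the displacement of the graph $N$. If $\phi$ and $d\phi$ vanish on the periodic orbit, then that orbit stays on $\cN$, so $\beta(\theta_0)=0$.

For $i=1,2,3$, let $\phi_i$ be a bump at a point of the periodic orbit, multiplied by the $i$-th power of a function that vanishes on the orbit and has nonzero derivative along $\partial_\theta\gamma_\theta$. Since $\Psi'=O(|\theta-\theta_0|^3)$, the derivative $\partial_{\lb_i}\Psi$ has leading term $c_i(\theta-\theta_0)^i$ with $c_i\neq0$. So $\partial_\lb\mathcal F$ is triangular and invertible.

\subsubsection{Obstruction \textup{(O1)} with hyperbolic periodic points}
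In this case the graph has finitely many periodic points, and the arc between two consecutive ones is a saddle connection. Choose three points $\theta_1,\theta_2,\theta_3$ of this arc, on distinct orbits. For nearby $H$, let $S_i$ be the integral of $I\,d\theta$ along the unstable curve of the first saddle up to $\theta=\theta_i$, then vertically, then along the stable curve of the second saddle. If the connection persists, then $\mathcal F=(S_1-S_3,S_2-S_3)$ vanishes. Here $k=0$.

For $i=1,2$, let $\phi_i$ have integral one on the $i$-th orbit, and vanish near the saddles and near the other two orbits. The vertical segments have zero length for the given Hamiltonian, so \eqref{EqStokes} gives $\partial_\lb\mathcal F=-\mathrm{id}$.

The obstructed Hamiltonians are thus covered by countably many thin sets. Lemma \ref{LmThin}, applied to the intervals $[1/i,i]$, proves Theorem \ref{ThmGen}. \qed

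\begin{thebibliography}{FPSS}
\bibitem[A64]{A64} V. I. Arnold, \emph{Instability of dynamical systems with several degrees of freedom}, Soviet Math. Dokl. 5 (1964), 581--585.
\bibitem[A66]{A66} V. I. Arnold, \emph{The stability problem and ergodic properties for classical dynamical systems}, Proc. Internat. Congr. Math. (Moscow, 1966).
\bibitem[Ba]{Ba} S. M. Bates, \emph{Toward a precise smoothness hypothesis in Sard's theorem}, Proc. Amer. Math. Soc. 117 (1993), 279--283.
\bibitem[BKZ]{BKZ} P. Bernard, V. Kaloshin and K. Zhang, \emph{Arnold diffusion in arbitrary degrees of freedom and normally hyperbolic invariant cylinders}, Acta Math. 217 (2016), 1--79.
\bibitem[BT]{BT} H. Broer and F. Tangerman, \emph{From a differentiable to a real analytic perturbation theory, applications to the Kupka Smale theorems}, Ergodic Theory Dynam. Systems 6 (1986), 345--362.
\bibitem[CL]{CL} Q. Chen and R. de la Llave, \emph{Analytic genericity of diffusing orbits in a priori unstable Hamiltonian systems}, arXiv:2103.03847.
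\bibitem[C17]{C17} C.-Q. Cheng, \emph{Dynamics around the double resonance}, Camb. J. Math. 5 (2017), 153--228.
\bibitem[C19]{C19} C.-Q. Cheng, \emph{The genericity of Arnold diffusion in nearly integrable Hamiltonian systems}, Asian J. Math. 23 (2019).
\bibitem[CX]{CX} C.-Q. Cheng and J. Xue, \emph{Arnold diffusion in nearly integrable Hamiltonian systems of arbitrary degrees of freedom}, arXiv:1503.04153; see also \emph{Arnold diffusion for nearly integrable Hamiltonian systems}, Sci. China Math. 66 (2023), 1649--1712.
\bibitem[CY]{CY} C.-Q. Cheng and J. Yan, \emph{Existence of diffusion orbits in a priori unstable Hamiltonian systems}, J. Differential Geom. 67 (2004), 457--517.
\bibitem[DLS]{DLS} A. Delshams, R. de la Llave and T. M. Seara, \emph{Geometric properties of the scattering map of a normally hyperbolic invariant manifold}, Adv. Math. 217 (2008), 1096--1153.
\bibitem[DZ]{DZ} A. Delshams and K. Zhang, \emph{Generic global diffusion for analytic uncoupled a priori unstable systems}, arXiv:2412.11349.
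\bibitem[El]{El} L. H. Eliasson, \emph{Biasymptotic solutions of perturbed integrable Hamiltonian systems}, Bol. Soc. Brasil. Mat. 25 (1994), 57--76.
\bibitem[FPSS]{FPSS} B. Fayad, J. Paradela, M. Saprykina and T. M. Seara, \emph{On the density of Lyapunov unstable elliptic equilibria}, arXiv:2609.03722.
\bibitem[GT]{GT} V. Gelfreich and D. Turaev, \emph{Arnold diffusion in a priori chaotic symplectic maps}, Comm. Math. Phys. 353 (2017), 507--547.
\bibitem[GLS]{GLS} M. Gidea, R. de la Llave and T. M. Seara, \emph{A general mechanism of diffusion in Hamiltonian systems: qualitative results}, Comm. Pure Appl. Math. 73 (2020), 150--209.
\bibitem[GM]{GM} M. Gidea and J.-P. Marco, \emph{Diffusion along chains of normally hyperbolic cylinders}, arXiv:1708.08314.
\bibitem[He]{He} M. Herman, \emph{Sur les courbes invariantes par les diff\'eomorphismes de l'anneau}, vol. 1, Ast\'erisque 103--104 (1983).
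\bibitem[HPS]{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.
\bibitem[KZ]{KZ} V. Kaloshin and K. Zhang, \emph{Arnold diffusion for smooth systems of two and a half degrees of freedom}, Ann. of Math. Stud. 208, Princeton, 2020.
\bibitem[MM]{MM} R. S. MacKay and J. D. Meiss, \emph{Linear stability of periodic orbits in Lagrangian systems}, Phys. Lett. A 98 (1983), 92--94.
\bibitem[M82]{M82} J. Mather, \emph{Glancing billiards}, Ergodic Theory Dynam. Systems 2 (1982), 397--403.
\bibitem[M04]{M04} J. Mather, \emph{Arnold diffusion. I. Announcement of results}, J. Math. Sci. 124 (2004), 5275--5289.
\bibitem[Mo]{Mo} R. Moeckel, \emph{Generic drift on Cantor sets of annuli}, Contemp. Math. 292 (2002), 163--171.
\bibitem[Sa]{Sa} L. Sabbagh, \emph{An inclination lemma for normally hyperbolic manifolds with an application to diffusion}, Ergodic Theory Dynam. Systems 35 (2015); arXiv:1302.4311.
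\bibitem[Tr]{Tr} D. Treschev, \emph{Multidimensional symplectic separatrix maps}, J. Nonlinear Sci. 12 (2002), 27--58.
\end{thebibliography}

\end{document}
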